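\documentclass[12pt]{article}

\usepackage{latexsym,amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\par\noindent{\sl Proof:}\enspace}{\quad$\Box$\medbreak}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\sA{\mathcal{A}}
\def\sB{\mathcal{B}}
\def\sF{\mathcal{F}}
\def\sI{\mathcal{I}}
\def\sM{\mathcal{M}}
\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}
\def\eps{\epsilon}
\def\ER{Erd\H{o}s-R\'{e}nyi}
\newcommand{\prodint}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{Spin systems on graphs with diverging degrees: long-range order down to the mean-field threshold}
\author{Claude}
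\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study quantum spin systems on the hypercube and on other graphs of diverging degree, possibly with randomly deleted edges. For every nearest-neighbour interaction and every positive temperature, we prove that the Gibbs state on the hypercube is asymptotically a mixture of the product states selected by mean-field theory. This gives the exact critical temperature of the Heisenberg ferromagnet on the hypercube, macroscopic cycles in T\'oth's weighted stirring model throughout the ordered phase, and Bose-Einstein condensation of hard-core bosons away from half filling. For classical spins, the same estimate gives phase coexistence on $\Z^D$, for large $D$, whenever mean-field theory breaks a discrete symmetry. In particular, Potts antiferromagnets order at inverse temperatures of order $1/D$. The deleted edges are handled by a localized form of the $\infty\to1$ estimate that Oliveira and Reis used for diffusions on sparse random graphs.
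\end{abstract}

\section{Introduction}

Mean-field theory treats the neighbours of a spin as independent copies of one another. Its predictions should become exact as the number of neighbours grows. For the free energy this has been proved in great generality. Much less is known about the prediction that distant spins are ordered.

As an example, place a spin $1/2$ at each of the $n=2^D$ vertices of the hypercube $\{0,1\}^D$, and let $\Pi_{xy}$ exchange the spins at $x$ and $y$. The Heisenberg ferromagnet is the state proportional to
\begin{equation}\label{eq:heis}
\exp\Big(\frac{\beta}{D}\sum_{xy\text{ an edge}}\Pi_{xy}\Big).
\end{equation}
T\'oth \cite{Toth93} expressed its correlations through the cycles of a product of random transpositions, weighted by $2^{\#\text{cycles}}$. On the complete graph, with the coupling again divided by the degree, the model orders exactly when $\beta>2$ \cite{Toth90,Penrose}.

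The hypercube is harder. Rotating all spins in one half of the cube affects a fraction $1/D$ of the edges, so it costs $O(n/D)$ in free energy. The first correction to mean-field theory has the same size. Hence a mean-field approximation of the free energy, even one with the optimal error, does not tell an ordered state from a twisted one. Nor can one use reflection positivity, which fails for (\ref{eq:heis}).

\begin{question}\label{q:heis}Does the model (\ref{eq:heis}) have long-range order for every $\beta>2$?\end{question}

\begin{question}\label{q:general}Is the order predicted by mean-field theory present for general interactions, after random deletion of edges, and on $\Z^D$ for large $D$?\end{question}

Koteck\'y, Mi\l o\'s and Ueltschi \cite{KMU} raised the problem of long cycles for the weighted model on the hypercube. Adamczak, Kotowski and Mi\l o\'s \cite{AKM} conjectured the critical value on two-dimensional Hamming graphs, and singled out the hypercube as a case requiring new ideas.

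\subsection{Our contribution}

We answer Question \ref{q:heis} positively, as a special case of Theorem \ref{thm:main}:
\begin{center}
On the hypercube, the Gibbs state of any nearest-neighbour Hamiltonian\\ is asymptotically a mixture of mean-field phases.
\end{center}
This holds at every positive temperature, including transition points, and uniformly over the positions of the observed spins. The interaction needs no symmetry or positivity, and the phases may be degenerate. Each edge may be kept with any fixed positive probability. For ferromagnets the theorem covers all Hamming graphs of diverging degree, and \ER\ graphs of diverging average degree.

Corollary \ref{cor:quantum} gives three applications: the critical temperature of the Heisenberg ferromagnet for every spin; the threshold for macroscopic cycles under the weight $\theta^{\#\text{cycles}}$, for every integer $\theta\geq2$; and the condensate density of hard-core bosons at every chemical potential.

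Theorem \ref{thm:lattice} concerns the infinite lattice. For classical spins with any nearest-neighbour interaction, it turns the breaking of a discrete symmetry in mean-field theory into phase coexistence on $\Z^D$ for all large $D$. For instance, the antiferromagnetic Potts model with an even number $q$ of colours has several Gibbs measures at inverse temperature $\beta/2D$, for every $\beta>q$ and large $D$. For odd $q$ we prove this when $\beta$ exceeds a constant depending on $q$.

We do not prove continuous symmetry breaking in a fixed dimension, and we do not identify the full law of the cycle lengths.

\subsection{Discussion and further background}

On the complete graph, Gibbs states were described by Fannes, Spohn and Verbeure \cite{FSV}. See \cite{Bjornberg,BFU} for the Heisenberg and interchange models. On general graphs of large degree, mean-field approximations of the energy and free energy were obtained in \cite{BH,BM,JKR,Eldan}, among others. For the reason given above, they do not decide Question \ref{q:heis}.

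For unweighted stirring on the hypercube, \cite{KMU} finds cycles of length $n^{1/2-\eps}$, and Hermon and Salez \cite{HS} find macroscopic cycles when $\beta$ is of order $D$. On $K_r\times K_r$, the results of \cite{AKM} give macroscopic cycles for $\beta>\theta$ and none for $\beta<1/\theta$, in our normalization. Random regular and other sparse random graphs are treated in \cite{Poudevigne,Klippel}. The recent preprints \cite{OA1,OA2} establish order for the Heisenberg ferromagnet in a fixed dimension at least three, at sufficiently low temperature. Their regime is different from ours, and neither result contains the other.

Reflection positivity gives condensation of hard-core lattice bosons at half filling \cite{DLS,ALSSY}. Through infrared bounds, it also justifies mean-field theory on $\Z^D$ for classical models with positive definite interactions \cite{BC}. Without such positivity, Peled and Spinka \cite{PS} prove order for a large class of discrete systems. For Potts antiferromagnets they need an inverse temperature of roughly $D^{-1/4}$ or more, while Dobrushin's criterion gives uniqueness only up to a multiple of $1/D$. As far as we know, Corollary \ref{cor:potts} is the first result that gives order at the latter scale for $q\geq 3$.

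Our treatment of deleted edges uses an idea of Oliveira and Reis \cite{OR}, who compare diffusions on a sparse random graph with a dense system. They write the interaction as a mixture of products of bounded one-particle functions, so that the graph enters only through bilinear forms in bounded vectors. They control these forms by Bennett's inequality and a union bound over $4^n$ pairs of sign vectors, following Gu\'edon and Vershynin \cite{GV}. The resulting $\infty\to1$ bound is not affected by a few large eigenvalues, and it holds however the vectors depend on the graph. It has order $n/\sqrt{d_*}$ when the average degree is $d_*$.

Measuring each site gives the same factorization for quantum spins, but on the hypercube we need an error $o(n/d_*)$. For the deleted edges we therefore localize the estimate. The cost $n\log4$ of the union bound is replaced by the relative entropy of the state with respect to a product state, which turns out to be $O(n/d_*)$, and the edges are given weights. Lemma \ref{lem:edges} combines this bound, with the randomness in the edges as in \cite{OR}, and a Hanson-Wright bound, with the randomness in the vectors. It shows that a vanishing fraction of the edges contributes $o(n/d_*)$ to the correction to mean-field theory. We can then cut a twisted state into nearly homogeneous regions and tile the graph with copies of one region. This removes the twist and preserves the correction, which we never have to compute.

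Three other ingredients are borrowed. Removing correlations by conditioning on a random sample goes back to \cite{Montanari,RT}, and to \cite{BH} for quantum states. Our bound for quadratic forms follows the proof of the Hanson-Wright inequality in \cite{RV}. The passage to $\Z^D$ uses the chessboard estimate \cite{FILS}, which Hadas and Spinka \cite{HaS} have used for a similar purpose in the hard-core model.

\subsection{Organization}

Section \ref{sec:prelim} collects facts about entropy, and Section \ref{sec:models} defines the models. Section \ref{sec:main} states the main theorems and derives them from a rigidity estimate, which is proved in Section \ref{sec:rigid}. Auxiliary lemmas are proved in Section \ref{sec:aux}. The appendix solves the mean-field problems that appear in the corollaries.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_F$ for the operator, trace and Frobenius norms. A \emph{state} is a density matrix, and probability vectors are identified with diagonal states. The marginal of $\nu$ on a set $X$ of tensor factors is $\nu_X$. Entropy and relative entropy are
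\[S(\nu):=-\tr\nu\log\nu,\qquad H(\nu\mid\nu'):=\tr\nu(\log\nu-\log\nu').\]
We use the following standard facts \cite{OP}. Entropy is strongly subadditive. The entropy of a mixture of $\ell$ states exceeds their average entropy by at most $\log\ell$. Relative entropy does not increase under channels, and $\|\nu-\nu'\|_1^2\leq2H(\nu\mid\nu')$ (Pinsker's inequality). For Hermitian $W$,
\begin{equation}\label{eq:gibbs}
\tr W\nu+S(\nu)=\log\tr e^W-H(\nu\mid e^W/\tr e^W).
\end{equation}
For probability measures $\mathsf L,\mathsf L_0$, a function $F$ and $\lambda>0$, this implies
\begin{equation}\label{eq:DV}
\E_{\mathsf L}F\leq\lambda^{-1}\big(H(\mathsf L\mid\mathsf L_0)+\log\E_{\mathsf L_0}e^{\lambda F}\big).
\end{equation}
We also use the elementary step in Bennett's inequality:
\begin{equation}\label{eq:bennett}
\E X=0,\ |X|\leq b\quad\Longrightarrow\quad\log\E e^X\leq e^b\,\E X^2.
\end{equation}

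\begin{lemma}[Shearer's inequality]\label{lem:shearer}
Let $\nu$ be a state on factors indexed by $[N]:=\{1,\dots,N\}$, let $\tau_i$ be a state on the $i$th factor, and assume $f(B):=H(\nu_B\mid\bigotimes_{i\in B}\tau_i)$ is finite for all $B\subset[N]$. If $B$ is random and contains each index with probability at most $t$, then $\E f(B)\leq tf([N])$. If $B_1,B_2,\dots$ are disjoint, then $\sum_jf(B_j)\leq f([N])$.
\end{lemma}
\begin{proof}
Strong subadditivity makes $f$ supermodular, so that
\[f(B)\leq\sum_{i\in B}\big(f([i])-f([i-1])\big).\]
The increments are nonnegative and add up to $f([N])$.
\end{proof}

Each spin will live on $\C^q$. Fix positive semidefinite matrices $O_1,\dots,O_\ell$ that sum to the identity and span the Hermitian $q\times q$ matrices. \emph{Measuring} a site $x$ with these matrices produces an outcome $Y_x\in[\ell]$. Every Hermitian operator $B$ on two sites can be written as
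\begin{equation}\label{eq:factor}
B=\sum_{i,j}f_B(i,j)\,O_i\otimes O_j,\qquad|f_B|\leq C\|B\|.
\end{equation}
By duality, $\|B\|_1\leq C\sum_{i,j}|\tr B(O_i\otimes O_j)|$. Throughout, $C$ and $c$ are positive constants that depend only on $q$ and on the operators $K,h$ introduced next.

\section{The models}\label{sec:models}

\subsection{Definition}

A model is specified by the following data.
\begin{enumerate}
\item A Hermitian operator $K$ on $\C^q\otimes\C^q$ that commutes with the exchange of the factors, and a Hermitian operator $h$ on $\C^q$. These are fixed, and include the inverse temperature.
\item A connected $d$-regular graph $G=(V,E)$ with $n$ vertices.
\item A probability $p\in(0,1]$ of keeping an edge. We set $d_*:=pd$.
\end{enumerate}
The graph and $p$ vary along a sequence whose index we omit. Limits are taken along this sequence.

\begin{definition}
The \emph{bonds} $J=(J_e)_{e\in E}$ are independent, equal to $1/p$ with probability $p$ and to $0$ otherwise. Their law is $\bP$. The \emph{Gibbs state} on $(\C^q)^{\otimes V}$ is
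\[\omega^J:=\frac{e^{W_J}}{Z_J},\qquad W_J:=\frac1d\sum_{e=xy\in E}J_eK_{xy}+\sum_{x\in V}h_x,\qquad Z_J:=\tr e^{W_J}.\]
\end{definition}
When $p=1$ nothing is random. The model is \emph{classical} if $K$ and $h$ are diagonal.

\subsection{Technical assumptions}

The first assumption excludes frustration. It puts no restriction on the interaction when the graph is the hypercube.

\begin{assumption}\label{ass:frustration}We are in one of two cases.
\begin{itemize}
\item[(B)] $G$ is bipartite. We call its two classes \emph{even} and \emph{odd}.
\item[(F)] $K$ is \emph{ferromagnetic}: $\tr K(\tau\otimes\tau)\geq0$ for every traceless Hermitian $\tau$. We call all vertices even.
\end{itemize}
\end{assumption}

\begin{assumption}\label{ass:symmetry}
There is a group $\sA$ of automorphisms of $G$ that preserves parity and is transitive on the edges and on each parity class.
\end{assumption}

Let $P$ be the adjacency matrix divided by $d$. Let $\gamma$ be the gap between its two largest eigenvalues, and put $\kappa:=n^{-1}\tr P^8$. Note that $1/n\leq\kappa\leq1/d$.

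\begin{assumption}\label{ass:gap}
We have $d_*\to\infty$, $\liminf\gamma d_*>0$ and $\kappa=o(\gamma^3)$.
\end{assumption}

The condition $d_*\to\infty$ cannot be dropped, because a positive fraction of the spins could then be isolated.

\subsection{Examples: Hamming graphs and tori}\label{sec:examples}

The Hamming graph is the Cartesian product of $D$ copies of $K_r$. It has $d=D(r-1)$ and $\gamma=r/d$. A uniformly chosen eigenvalue of $P$ is the average of $D$ independent centred variables, bounded by $1$ and of variance $1/(r-1)$. Expanding the eighth power gives $\kappa\leq C/(D^4(r-1))$, so $\kappa/\gamma^3\leq C/d$. Hence Assumption \ref{ass:gap} holds whenever
\[d_*\to\infty\quad\text{and}\quad\liminf pr>0.\]
For $r=2$ this covers the hypercube with any fixed $p$, in case (B). In case (F) it covers every Hamming graph of diverging degree with $p=1$, and, with $D=1$, the \ER\ graph $G(n,p)$ with $np\to\infty$.

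For the torus $(\Z/L\Z)^D$ with $L\geq4$ even, the same computation gives $\kappa\leq C/D^4$ uniformly in $L$. Assumption \ref{ass:gap} holds if $L$ and $p$ are fixed and $D\to\infty$. Assumption \ref{ass:symmetry} is clear in all of these examples.

\section{Main results: mean-field order}\label{sec:main}

\subsection{Mean-field phases}

For states $\rho,\rho'$ on $\C^q$, define
\[\Phi(\rho,\rho'):=\tfrac12\big[\tr K(\rho\otimes\rho')+\tr h(\rho+\rho')+S(\rho)+S(\rho')\big],\qquad\Phi_*:=\max\Phi.\]
Let $K[\rho']$ be the operator with $\tr\rho K[\rho']=\tr K(\rho\otimes\rho')$ for all $\rho$, and let $\psi(\rho')$ be the state proportional to $\exp(K[\rho']+h)$. The map $\psi$ is Lipschitz, and $\psi(\rho')\geq c\,\Id$.

\begin{definition}
A \emph{phase} is an element of the compact set
\[\sM:=\{\sigma:\Phi(\sigma,\psi(\sigma))=\Phi_*\}.\]
For a phase $\sigma$, put $\sigma^x:=\sigma$ if $x$ is even and $\sigma^x:=\psi(\sigma)$ if $x$ is odd.
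\end{definition}

A \emph{profile} is a family $(\rho_x)_{x\in V}$ of one-site states. We measure its distance from optimality by
\[\Delta_{xy}:=\Phi_*-\Phi(\rho_x,\rho_y),\qquad\overline\Delta:=\frac1{|E|}\sum_{xy\in E}\Delta_{xy}.\]
The profile also suggests a phase $t_x$ at each vertex. In case (B), set $t_x:=\rho_x$ for even $x$ and $t_x:=\psi(\rho_x)$ for odd $x$. In case (F), set $t_x:=\psi(\rho_x)$. We say that $x$ is \emph{$\eta$-ordered}, with phase $\sigma\in\sM$, if $\|\rho_x-\sigma^x\|_1+\|t_x-\sigma\|_1\leq\eta$. Let $U_\eta$ be the set of vertices that are not $\eta$-ordered.

\begin{lemma}[Proof in Subsection \ref{sub:phases}]\label{lem:phases}
The maximizers of $\Phi$ are the pairs $(\sigma,\psi(\sigma))$ with $\sigma\in\sM$. The map $\psi$ is an involution of $\sM$, equal to the identity in case (F). For every profile and $\eta>0$:
\begin{enumerate}
\item[(a)] $\|t_x-t_y\|_1^2\leq C\Delta_{xy}$ for every edge $xy$.
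\item[(b)] The fraction of edges that meet $U_\eta$, and hence $|U_\eta|/n$, is at most $C_\eta\overline\Delta$, where $C_\eta$ depends only on $\eta,K,h$.
\item[(c)] If $x,y\notin U_\eta$ and $x$ has phase $\sigma$, then $\|\rho_y-\sigma^y\|_1\leq C(\eta+\|t_x-t_y\|_1)$.
\item[(d)] For every probability measure $\pi$ on $V$ there is $\sigma\in\sM$ with
\[\sum_y\pi(y)\|\rho_y-\sigma^y\|_1\leq C\Big(\eta+\pi(U_\eta)+\sum_{x,y}\pi(x)\pi(y)\|t_x-t_y\|_1\Big).\]
\end{enumerate}
\end{lemma}

\subsection{Main theorems}

\begin{theorem}[Main theorem; proof in Subsection \ref{sub:proofmain}]\label{thm:main}
Under Assumptions \ref{ass:frustration}, \ref{ass:symmetry} and \ref{ass:gap}, there are probability measures $Q^J$ on $\sM$ such that, for every fixed $k$,
\[\max_{X\subset V,\ |X|\leq k}\ \E\,\Big\|\omega^J_X-\int_{\sM}\bigotimes_{x\in X}\sigma^x\,Q^J(d\sigma)\Big\|_1\longrightarrow0.\]
Suppose that the group of unitaries $U$ with $[U\otimes U,K]=0$ and $[U,h]=0$ acts transitively on $\sM$ by conjugation. Then $Q^J$ can be taken to be the invariant probability measure on $\sM$.
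\end{theorem}

For an integer $\theta\geq2$, the \emph{weighted stirring model} is defined as follows. Run Poisson clocks of rate $\beta/d_*$ on the retained edges for unit time, compose the corresponding transpositions, and bias the law by $\theta^{\#\text{cycles}}$. Put
\[\beta_c(2):=2,\qquad\beta_c(\theta):=\frac{2(\theta-1)}{\theta-2}\log(\theta-1)\quad(\theta\geq3).\]

\begin{corollary}[Proof in Appendix \ref{app}]\label{cor:quantum}
Make Assumptions \ref{ass:symmetry} and \ref{ass:gap}; for instance, let $G$ be the hypercube and fix $p$. The limits of two-point functions below hold in $L^1(\bP)$, uniformly over $x\neq y$.
\begin{enumerate}
\item {\em Heisenberg ferromagnet.} Let $\mathbf S=(S^1,S^2,S^3)$ be the spin-$j$ matrices, $K=\beta\sum_iS^i\otimes S^i$ and $h=0$. Then $\tr(\omega^J\,\mathbf S_x\cdot\mathbf S_y)\to m^2$, where $m$ is the largest solution of $m=\tr(S^3e^{\beta mS^3})/\tr e^{\beta mS^3}$. The limit is positive exactly when $\beta>3/(j(j+1))$.
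\item {\em Weighted stirring.} If $\beta<\beta_c(\theta)$, the longest cycle has length $o(n)$ in probability. If $\beta>\beta_c(\theta)$, then
\[\lim_{\eps\downarrow0}\liminf\ {\rm Prob}(\text{some cycle has length at least }\eps n)=1.\]
In that case $x$ and $y$ share a cycle with limiting probability $m^2/(\theta+1)$, where $m>0$ is the largest solution of $e^{-\beta m}=(1-m)/(1+(\theta-1)m)$.
\item {\em Hard-core bosons.} Let $\mathsf b$ be the annihilation operator on $\C^2$, let $K=\beta(\mathsf b^*\otimes\mathsf b+\mathsf b\otimes\mathsf b^*)$ and $h=\beta\mu\,\mathsf b^*\mathsf b$. Let $v_\beta$ be the largest solution of $v=\tanh(\beta v/2)$. Then
\[\tr(\omega^J\,\mathsf b_x^*\mathsf b_y)\to\tfrac14\max\{v_\beta^2-\mu^2,0\}.\]
When this is positive, the limiting particle density is $(1+\mu)/2$.
\end{enumerate}
\end{corollary}

Now take a classical model on $\Z^D$, with $d=2D$ and $p=1$. The maximizers of $\Phi$ are then pairs of probability vectors, because $\psi$ takes diagonal values. Call a pair \emph{symmetric} if it has the form $(\rho,\rho)$, with $\rho$ invariant under all permutations of $[q]$ that preserve $K$ and $h$.

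\begin{theorem}[Infinite lattice; proof in Subsection \ref{sub:prooflattice}]\label{thm:lattice}
Suppose that the maximizers of $\Phi$ can be partitioned into finitely many closed sets, none of whose convex hulls contains a symmetric pair. Then, for all large $D$, the classical model on $\Z^D$ has more than one Gibbs measure.
\end{theorem}

If $\sM$ is finite, the hypothesis just says that no maximizer is symmetric.

\begin{corollary}[Proof in Appendix \ref{app}]\label{cor:potts}
For every $q\geq2$ there is $\beta_0(q)<\infty$, equal to $q$ when $q$ is even, with the following property. If $\beta>\beta_0(q)$ and $D$ is large in terms of $q$ and $\beta$, then the antiferromagnetic $q$-state Potts model on $\Z^D$, with weight $e^{-\beta/2D}$ per monochromatic edge, has more than one Gibbs measure.
\end{corollary}

\subsection{Proof of the main theorem}\label{sub:proofmain}

\noindent{\bf Step 1:} {\em decompose the Gibbs state into pieces with almost optimal profiles.}\\

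This is the content of the next theorem, which does not involve the spectral gap. The essential point is the bound $o(s)$, as opposed to $O(s)$, for $\overline\Delta$.

\begin{theorem}[Rigidity; proof in Section \ref{sec:rigid}]\label{thm:rigid}
Make Assumptions \ref{ass:frustration} and \ref{ass:symmetry}. Let $s\to0$ satisfy $s\geq1/d_*$ and $\kappa=o(s^3)$, and let $\varpi^J$ be states with $\E H(\varpi^J\mid\omega^J)=o(sn)$. Then there are a finitely valued random variable $a$, coupled with $J$, a set $T=T(a)\subset V$ and states $\nu_a^J$ with the following properties.
\begin{enumerate}
\item $T$ is independent of $J$, $\max_x{\rm Prob}(x\in T)\to0$, and
\[\E[\nu_a^J\mid J,T]=\varpi^J_{V\setminus T}\otimes(\Id/q)^{\otimes T}.\]
\item Let $(\rho_x)$ be the profile of one-site marginals of $\E[\nu_a^J\mid a]$. Uniformly over a set of values of $a$ whose probability tends to $1$,
\[\E\Big[H\Big(\nu_a^J\ \Big|\ \bigotimes_x\rho_x\Big)\ \Big|\ a\Big]\leq Csn\qquad\text{and}\qquad\overline\Delta=o(s).\]
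\end{enumerate}
\end{theorem}

We apply it with $\varpi^J=\omega^J$ and $s:=\max\{1/d_*,(\kappa\gamma^3)^{1/6}\}$. By Assumption \ref{ass:gap}, we have $s\to0$, $\kappa=o(s^3)$ and $s=O(\gamma)$.\\

\noindent{\bf Step 2:} {\em each piece is close to a single phase.}\\

Fix a value of $a$ for which item 2 holds. The Poincar\'e inequality for $P$ and Lemma \ref{lem:phases}(a) give
\[\frac1{n^2}\sum_{x,y}\|t_x-t_y\|_1^2\leq\frac{C\overline\Delta}{\gamma}\longrightarrow0.\]
By parts (b) and (d) of that lemma, there is $\sigma=\sigma(a)\in\sM$ such that $n^{-1}\sum_x\|\rho_x-\sigma^x\|_1\to0$. For the other values of $a$, choose $\sigma(a)$ arbitrarily.

Let $|X|\leq k$ and let $g$ be uniform in $\sA$. Each vertex belongs to $gX$ with probability at most $2k/n$. By Lemma \ref{lem:shearer} and Pinsker's inequality,
\[\E\Big[\Big\|(\nu_a^J)_{gX}-\bigotimes_{x\in gX}\sigma^x\Big\|_1\ \Big|\ a\Big]\leq C\sqrt{ks}+\frac{2k}n\sum_x\|\rho_x-\sigma^x\|_1\longrightarrow0.\]
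Let $Q_0^J$ be the law of $\sigma(a)$ given $J$. Item 1 and convexity of the norm give
\[\E\,\Big\|\omega^J_{gX}-\int\bigotimes_{x\in gX}\sigma^x\,Q_0^J(d\sigma)\Big\|_1\longrightarrow0,\]
uniformly in $X$, where the expectation is over $J$ and $g$. The translated bonds $gJ$ have law $\bP$. Moreover, $g$ identifies $\omega^{gJ}_{gX}$ with $\omega^J_X$, and $\sigma^{gx}=\sigma^x$. Thus the first assertion of Theorem \ref{thm:main} holds with $Q^J:=|\sA|^{-1}\sum_gQ_0^{gJ}$.

For the second assertion, average over the compact group of unitaries in the statement. This fixes $\omega^J_X$, does not increase the trace norm, and turns $Q^J$ into the invariant measure.\quad$\Box$

\subsection{Proof of the theorem on the infinite lattice}\label{sub:prooflattice}

Call the closed sets in the hypothesis \emph{classes}. Measure distances between pairs by the larger of the two $\ell^1$ distances. Choose $\delta>0$ so that distinct classes are more than $2\delta$ apart, and the convex hull of each class is more than $2\delta$ away from the symmetric pairs.

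We first work on the torus $(\Z/L\Z)^D$, with $D\geq2$ and $L$ a multiple of $4$, in case (B). Its Gibbs measure is $\omega$. A \emph{block} is a set $2z+\{0,1,2\}^D$. We give it the probability measure $\pi_z$ with independent coordinates of law $(\frac14,\frac12,\frac14)$. If $z$ is uniform and $x\sim\pi_z$, then $x$ is uniform on the torus.

Consider the four faces of a block that are orthogonal to the first two axes. The even sites of such a face have $\pi_z$-weight $1/8$, and so do its odd sites. To the face we associate the pair of $\pi_z$-weighted empirical distributions of the spins on these two sets. A block is \emph{good} if its four pairs are all within $\delta$ of one maximizer of $\Phi$, and \emph{bad} otherwise. A good block determines a class. Two good blocks that share one of these faces determine the same class.

\begin{claim}
There is $c_1>0$ such that $\omega(\text{all blocks are bad})\leq e^{-c_1n/d}$ for all large $D$ and all $L$.
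\end{claim}
\begin{proof}
Otherwise there is a sequence of tori, with $D\to\infty$, along which the measure $\varpi:=\omega(\,\cdot\mid\text{all blocks are bad})$ satisfies $H(\varpi\mid\omega)=o(n/d)$. Since $\kappa\leq C/d^4$, Theorem \ref{thm:rigid} applies with $s=1/d$. Fix $a$ for which item 2 holds. Let $z$ be uniform, and let $x,y$ be independent samples from $\pi_z$.

The Poincar\'e inequality for product measures bounds the variance of a function $f$ under $\pi_z$ by $C\sum_u\pi_z(u)\sum_{v\sim u}|f(u)-f(v)|^2$. Averaging over $z$ and using Lemma \ref{lem:phases}(a), we get
\[\E\|t_x-t_y\|_1^2\leq Cd\,\overline\Delta\longrightarrow0.\]
By parts (b) and (d), there are phases $\sigma_z$ with $\E\|\rho_x-\sigma_z^x\|_1\to0$. Also, ${\rm Prob}(x=y)\leq2^{-D}$, while Lemma \ref{lem:shearer} and Pinsker's inequality give
\[\E\big[\|(\nu_a)_{xy}-\rho_x\otimes\rho_y\|_1\,;\,x\neq y\big]\leq C\sqrt s.\]

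Sample a configuration from the diagonal of $\nu_a$. On average over $z$, each of the eight empirical distributions in block $z$ then has variance $o(1)$, and its mean is within $o(1)$ of $\sigma_z$ or $\psi(\sigma_z)$, according to parity. After averaging over $a$, this configuration is a sample from $\varpi$ in which the spins of $T$ have been resampled. The expected $\pi_z$-weight of $T$ is $o(1)$. Hence under $\varpi$ a uniform block is good with probability tending to $1$. This contradicts the definition of $\varpi$.
\end{proof}

Every classical nearest-neighbour model is reflection positive for reflections in planes through sites. The chessboard estimate \cite{FILS,Biskup} therefore gives the following. Let $\sB$ be an event in the block $\{0,1,2\}^D$ that is invariant under the maps $x_i\mapsto2-x_i$, and let $\sB_z$ be its translate by $2z$. Then, for every set $\mathcal Z$ of blocks,
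\[\omega\Big(\bigcap_{z\in\mathcal Z}\sB_z\Big)\leq\omega\Big(\bigcap_{\text{all }z}\sB_z\Big)^{2^D|\mathcal Z|/n}.\]
By the Claim, the blocks of $\mathcal Z$ are all bad with probability at most $\eps_D^{|\mathcal Z|}$, where $\eps_D:=\exp(-c_12^D/d)\to0$.

Suppose that the Gibbs measure on $\Z^D$ is unique. It is then the limit of the torus measures, so it satisfies the same bound. It is also mixing, and invariant under translations and under the permutations that preserve $K$ and $h$.

Consider only the blocks with $z_3=\dots=z_D=0$, which form a copy of $\Z^2$. For large $D$, the planar Peierls argument shows that any two of them are joined by a nearest-neighbour path of good blocks with probability at least $1-C\eps_D$. Let $u_i$ be the probability that a given block is good and has class $i$. Mixing gives $\sum_iu_i^2\geq1-C\eps_D$, so $u_i\geq1-C\eps_D$ for some $i$. The expectation of the pair associated with a face is then within $\delta+C\eps_D$ of the convex hull of class $i$. By invariance, this expectation is a symmetric pair. For large $D$ this contradicts the choice of $\delta$.\quad$\Box$

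\section{Rigidity}\label{sec:rigid}

This section proves Theorem \ref{thm:rigid}. Subsection \ref{sub:steps} gives the argument, using four lemmas. The two central ones are proved in the subsections that follow it.

\subsection{Proof of rigidity: main steps}\label{sub:steps}

\subsubsection{A variational problem for spins and bonds}

A \emph{joint state} $\nu$ consists of a law $\nu_{\rm b}\ll\bP$ for the bonds and a state $\nu^J$ for each $J$. We regard it as a block diagonal state, with a classical factor for each edge and a quantum factor for each vertex. We write $\E_\nu$ for expectation over $J\sim\nu_{\rm b}$. Put $\Lambda:=(s/\kappa^{1/3})^{1/2}$, so that
\begin{equation}\label{eq:Lambda}
\Lambda\to\infty,\qquad(1+\Lambda)\kappa^{1/3}=o(s),
\end{equation}
and define
\[\sF(\nu):=\E_\nu\big[\tr W_J\nu^J+S(\nu^J)\big]-(1+\Lambda)H(\nu_{\rm b}\mid\bP),\qquad\sF_*:=\sup_\nu\sF(\nu).\]
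The penalty is large enough that changing the law of the bonds gains almost nothing.

\begin{lemma}[Proof in Subsection \ref{sub:quenched}]\label{lem:quenched}
$\sF_*\leq\E\log Z_J+Cn/(\Lambda d_*)$.
\end{lemma}

Let $(\rho_x)$ be the profile of one-site marginals of $\E_\nu\nu^J$. For distinct vertices $x,y$, and for an edge $e=xy$, set
\[c_{xy}:=\E_\nu\nu^J_{xy}-\rho_x\otimes\rho_y,\qquad R_e:=\E_\nu[J_e\nu^J_{xy}]-\rho_x\otimes\rho_y.\]
For $A\subset V$, let $\nu_A$ be the marginal on the spins of $A$ and the bonds inside $A$. Let $\nu_{A,\rm b}$ and $\bP_A$ be the laws of these bonds under $\nu_{\rm b}$ and $\bP$. Define
\begin{align*}
\sI(A)&:=H\Big(\nu_A\ \Big|\ \bP_A\otimes\bigotimes_{x\in A}\rho_x\Big)+\Lambda H(\nu_{A,\rm b}\mid\bP_A),\\
\Gamma(A)&:=\frac1d\sum_{e\subset A}\tr KR_e-\sI(A).
\end{align*}
Lemma \ref{lem:shearer} applies to both terms of $\sI$. The chain rule gives
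\begin{gather}\label{eq:chain}
\sI(V)=\E_\nu H\Big(\nu^J\ \Big|\ \bigotimes_x\rho_x\Big)+(1+\Lambda)H(\nu_{\rm b}\mid\bP),\\ \nonumber
\E_\nu H\Big(\nu^J\ \Big|\ \bigotimes_x\rho_x\Big)=\sum_xS(\rho_x)-\E_\nu S(\nu^J).
\end{gather}
Since $G$ is regular, it follows that
\begin{equation}\label{eq:split}
\sF(\nu)=n\Phi_*-n\overline\Delta+\Gamma(V).
\end{equation}
Thus $\Gamma(V)$ is the correction to mean-field theory. Taking $\nu=\bP\otimes\bigotimes_x\sigma^x$ for a phase $\sigma$ shows that $\sF_*\geq n\Phi_*$.

\subsubsection{Conditioning on a sparse sample}

The large eigenvalues of $P$ will enter only through the quantity
\[\Theta(\nu):=\Big(n\kappa\sum_{x\neq y}\|c_{xy}\|_1^2\Big)^{1/2}.\]
We can make it small by measuring a few sites.

\begin{lemma}[Proof in Subsection \ref{sub:sample}]\label{lem:sample}
There are $a$, $T$ and $\nu_a^J$ that satisfy item 1 of Theorem \ref{thm:rigid} and have the following property. Let $\nu_a$ be the joint state formed by the law of $J$ given $a$ and the states $\nu_a^J$. Then $\E\Theta(\nu_a)\leq Cn\kappa^{1/3}$ and
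\[\E\sF(\nu_a)\geq\E\log Z_J-\E H(\varpi^J\mid\omega^J)-C(1+\Lambda)n\kappa^{1/3}.\]
\end{lemma}

By (\ref{eq:Lambda}) and Lemmas \ref{lem:quenched} and \ref{lem:sample}, the nonnegative variable $\sF_*-\sF(\nu_a)+\Theta(\nu_a)$ has mean $o(sn)$. By Markov's inequality, it is $o(sn)$ uniformly on an event whose probability tends to $1$. In view of (\ref{eq:chain}), it remains to prove a deterministic statement about sequences of joint states.
\begin{equation}\label{eq:goal}
\begin{array}{l}
\mbox{{\bf Goal:} if $\sF(\nu)\geq\sF_*-o(sn)$ and $\Theta(\nu)=o(sn)$,}\\
\mbox{then eventually $\sI(V)\leq Csn$, and $\overline\Delta=o(s)$.}
\end{array}
\end{equation}
From now on $\nu$ satisfies these two hypotheses.

\subsubsection{Correlations carried by few edges}

The next lemma is our edge correlation estimate. For weights $w_e\in[0,1]$, write $\overline w:=|E|^{-1}\sum_ew_e$.

\begin{lemma}[Proof in Subsection \ref{sub:edges}]\label{lem:edges}
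For every joint state, all weights $w_e\in[0,1]$ and $1\leq\lambda\leq d_*$,
\[\frac1d\sum_ew_e\|R_e\|_1\leq C\Big(\frac{\sI(V)}\lambda+\lambda\,\overline w\,\frac n{d_*}+\lambda^3\,\Theta(\nu)\Big).\]
\end{lemma}

First take $w\equiv1$ and let $\lambda$ be a large constant. Then (\ref{eq:split}) and $\sF_*\geq n\Phi_*$ give
\[n\overline\Delta+\sI(V)\leq\frac{\|K\|}d\sum_e\|R_e\|_1+o(sn)\leq\frac12\sI(V)+Csn.\]
Therefore
\begin{equation}\label{eq:apriori}
\overline\Delta\leq Cs,\qquad\sI(V)\leq Csn,\qquad\frac1d\sum_e\|R_e\|_1\leq Csn.
\end{equation}
This is the first half of the Goal. Now insert the bound on $\sI(V)$ in Lemma \ref{lem:edges}, pass to the limit with $\lambda$ fixed, and then let $\lambda\to\infty$. We obtain
\begin{equation}\label{eq:few}
\overline w\to0\quad\Longrightarrow\quad\frac1d\sum_ew_e\|R_e\|_1=o(sn).
\end{equation}

\subsubsection{Cutting and tiling}

A region on which the profile agrees with a phase cannot collect much more than its share of the optimal correction.

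\begin{lemma}[Proof in Subsection \ref{sub:tiling}]\label{lem:tiling}
Consider a joint state and a nonempty set $A\subset V$ such that $\rho_x=\sigma^x$ on $A$, for some phase $\sigma$. Let $\alpha$ be the fraction of edges inside $A$, and $b$ the fraction with exactly one endpoint in $A$. Then
\[\Gamma(A)\leq\alpha\,(\sF_*-n\Phi_*)+\frac b{\alpha+b}\,\frac{\|K\|}d\sum_{e\subset A}\|R_e\|_1.\]
\end{lemma}

Fix a small $\eta>0$. Cover the Hermitian $q\times q$ matrices by a uniformly shifted cubic grid of mesh $\eta$. The points $t_x$ and $t_y$ fall in different cells with probability at most $C\|t_x-t_y\|_1/\eta$. By Lemma \ref{lem:phases}(a), some shift separates the endpoints of at most a fraction $C\overline\Delta^{1/2}/\eta$ of the edges. Fix such a shift, and partition $V\setminus U_\eta$ into sets $V_i$ according to the cell of $t_x$.

Call an edge \emph{loose} if it lies inside no $V_i$. By Lemma \ref{lem:phases}(b) and (\ref{eq:apriori}), the fraction of loose edges tends to $0$. Lemma \ref{lem:shearer} gives $\sum_i\sI(V_i)\leq\sI(V)$. Applying (\ref{eq:few}) to the indicator of the loose edges, we conclude that
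\begin{equation}\label{eq:cut}
\Gamma(V)\leq\sum_i\Gamma(V_i)+o(sn).
\end{equation}

By Lemma \ref{lem:phases}(c), there are phases $\sigma_i$ with $\|\rho_x-\sigma_i^x\|_1\leq C\eta$ on $V_i$. We next correct these marginals exactly. Since $\sigma_i^x\geq c\,\Id$, we can choose $u\in(0,1)$, with $u\leq C\eta$, so that
\[\tau_x:=\sigma_i^x+\frac{1-u}u(\sigma_i^x-\rho_x)\qquad(x\in V_i)\]
is always a state. At each $x\in V_i$ apply the channel $B\mapsto(1-u)B+u(\tr B)\tau_x$, which sends $\rho_x$ to $\sigma_i^x$. Mark the quantities associated with the new joint state by a tilde.

Monotonicity of relative entropy gives $\widetilde\sI(V_i)\leq\sI(V_i)$. The operator $\widetilde R_e$ is the image of $R_e$ under the product of the two channels. Hence $\|\widetilde R_e\|_1\leq\|R_e\|_1$ and $\|\widetilde R_e-R_e\|_1\leq4u\|R_e\|_1$. With (\ref{eq:apriori}), this yields
\begin{equation}\label{eq:repair}
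\sum_i\Gamma(V_i)\leq\sum_i\widetilde\Gamma(V_i)+C\eta sn.
\end{equation}

Apply Lemma \ref{lem:tiling} to the new state and each $V_i$, with parameters $\alpha_i,b_i$. The error terms correspond to the weights $w_e=b_i/(\alpha_i+b_i)$ for $e\subset V_i$, and $w_e=0$ for loose $e$. Here $\overline w\leq\sum_ib_i\to0$, so (\ref{eq:few}) applies again. As $\sum_i\alpha_i\leq1$ and $\sF_*\geq n\Phi_*$, we get
\begin{equation}\label{eq:tile}
\sum_i\widetilde\Gamma(V_i)\leq\sF_*-n\Phi_*+o(sn).
\end{equation}
Combining (\ref{eq:split}) with (\ref{eq:cut})--(\ref{eq:tile}) gives
\[n\overline\Delta=n\Phi_*+\Gamma(V)-\sF(\nu)\leq\sF_*-\sF(\nu)+C\eta sn+o(sn).\]
Thus $\limsup\overline\Delta/s\leq C\eta$. Since $\eta$ is arbitrary, this proves (\ref{eq:goal}) and Theorem \ref{thm:rigid}.\quad$\Box$

\subsection{The edge correlation estimate}\label{sub:edges}

We prove Lemma \ref{lem:edges}. Write $R_e=R_e'+c_{xy}$, with $R_e':=\E_\nu[(J_e-1)\nu_{xy}^J]$. Measure every site. Let $\mathsf L$ be the law of $(J,Y)$ under $\nu$, and let $\mathsf L_0$ be its law under $\bP\otimes\bigotimes_x\rho_x$. Then $H(\mathsf L\mid\mathsf L_0)\leq\sI(V)$, and all coordinates are independent under $\mathsf L_0$.

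\subsubsection{Random edges and bounded vectors}

By duality and (\ref{eq:factor}), there are functions $|f_e|\leq C$ such that
\[\frac1d\sum_ew_e\|R'_e\|_1=\E_{\mathsf L}F,\qquad F:=\frac1d\sum_{e=xy}w_e(J_e-1)f_e(Y_x,Y_y).\]
Under $\mathsf L_0$ and given $Y$, the terms of $F$ are independent, centred and bounded by $C/d_*$. Their variances add up to at most $C\sum_ew_e/(pd^2)\leq C\overline wn/d_*$. Since $\lambda\leq d_*$, inequality (\ref{eq:bennett}) gives $\log\E_{\mathsf L_0}e^{\lambda F}\leq C\lambda^2\overline wn/d_*$. In place of the union bound of \cite{OR}, we use (\ref{eq:DV}):
\begin{equation}\label{eq:part1}
\frac1d\sum_ew_e\|R'_e\|_1\leq\frac{\sI(V)}\lambda+C\lambda\,\overline w\,\frac n{d_*}.
\end{equation}

\subsubsection{Fixed edges and random vectors}

\begin{lemma}[Proof in Subsection \ref{sub:HW}]\label{lem:HW}
Let $\xi_x\in\R^\ell$ be independent centred vectors of length at most $2$. Let $M$ be a symmetric block matrix with zero diagonal blocks and $\|M\|\leq1/32$. Then $\log\E e^{\prodint{\xi}{M\xi}}\leq256\|M\|_F^2$.
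\end{lemma}

Put $\xi_x^i:={\bf1}\{Y_x=i\}-\tr O_i\rho_x$. These variables are centred under both laws, and $\E_{\mathsf L}\xi_x^i\xi_y^j=\tr c_{xy}(O_i\otimes O_j)$ for $x\neq y$. Define a symmetric matrix, supported on the edges, by
\[M_{(x,i),(y,j)}:=w_{xy}\,P_{xy}\,{\rm sign}\big(\E_{\mathsf L}\xi_x^i\xi_y^j\big).\]
By the dual form of (\ref{eq:factor}),
\[\frac1d\sum_{e=xy}w_e\|c_{xy}\|_1\leq C\,\E_{\mathsf L}\prodint{\xi}{M\xi}.\]
We have $\|M\|_F^2\leq\ell^2\overline wn/d$. Since $|M_{(x,i),(y,j)}|\leq P_{xy}$, we also have $\tr M^8\leq\ell^8n\kappa$.

Split the spectral decomposition of $M$ into the part with eigenvalues of modulus at most $1/(64\lambda)$ and the rest. Delete the diagonal blocks of both parts, and call the results $M'$ and $M''$. Then $M=M'+M''$, because $M$ has zero diagonal blocks. The deletion at most doubles the operator norm and does not increase the Frobenius norm. Hence
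\[\|\lambda M'\|\leq\frac1{32},\qquad\|M'\|_F\leq\|M\|_F,\qquad\|M''\|_F^2\leq(64\lambda)^6\,\ell^8n\kappa.\]
For $M'$ we use (\ref{eq:DV}) and Lemma \ref{lem:HW}, and for $M''$ the Cauchy-Schwarz inequality:
\[\E_{\mathsf L}\prodint{\xi}{M'\xi}\leq\frac{\sI(V)}\lambda+C\lambda\,\overline w\,\frac nd,\qquad\E_{\mathsf L}\prodint{\xi}{M''\xi}\leq C\lambda^3\,\Theta(\nu).\]
Together with (\ref{eq:part1}) and $d\geq d_*$, these bounds prove the lemma.\quad$\Box$

\subsection{Tiling the graph with one region}\label{sub:tiling}

We prove Lemma \ref{lem:tiling}. If $\alpha=0$, then $\Gamma(A)\leq0$ and there is nothing to show. Otherwise, let $g_1,g_2,\dots$ be independent and uniform in $\sA$, and set
\[B_j:=A\setminus\bigcup_{l<j}g_j^{-1}g_lA.\]
Almost surely the sets $g_jB_j$ partition $V$, and only finitely many of them are nonempty.

We build a new joint state from these tiles. On $g_jB_j$ and the bonds inside it, place the image of $\nu_{B_j}$ under $g_j$. Take the tensor product over $j$, and sample the bonds between tiles independently from $\bP$. Because $\sA$ preserves parity, the new profile is $(\sigma^x)_{x\in V}$, for which $\overline\Delta=0$. Edges between tiles have $R_e=0$, and $\sI$ is additive over the tiles. By (\ref{eq:split}),
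\[\sum_j\Gamma(B_j)\leq\sF_*-n\Phi_*.\]

Given $g_j$, the automorphisms $g_j^{-1}g_l$ with $l<j$ are independent and uniform. By edge transitivity, each edge inside $A$ lies inside $B_j$ with probability exactly $(1-\alpha-b)^{j-1}$. A uniform translate of $A$ contains a given edge with probability $\alpha$, so it contains a given vertex with probability at least $\alpha$. Hence each vertex and each edge of $A$ lies in $B_j$ with probability at most $(1-\alpha)^{j-1}$. Lemma \ref{lem:shearer} then gives $\E\sI(B_j)\leq(1-\alpha)^{j-1}\sI(A)$. Taking expectations and summing over $j$, we find
\[\frac1{\alpha+b}\cdot\frac1d\sum_{e\subset A}\tr KR_e-\frac{\sI(A)}\alpha\leq\sF_*-n\Phi_*.\]
Multiply by $\alpha$ and rearrange.\quad$\Box$

\section{Proofs of the auxiliary lemmas}\label{sec:aux}

\subsection{Properties of phases}\label{sub:phases}

We prove Lemma \ref{lem:phases}. By (\ref{eq:gibbs}) and Pinsker's inequality,
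\begin{equation}\label{eq:response}
\Phi_*-\Phi(\rho,\rho')\geq\Phi(\psi(\rho'),\rho')-\Phi(\rho,\rho')\geq\tfrac14\|\rho-\psi(\rho')\|_1^2.
\end{equation}
As $\Phi$ is symmetric, every maximizer satisfies $\rho=\psi(\rho')$ and $\rho'=\psi(\rho)$. This describes the maximizers and shows that $\psi$ is an involution of $\sM$. In case (B), inequality (\ref{eq:response}) is also (a).

In case (F), put $\tau:=\rho-\rho'$. Then
\[\Phi(\rho,\rho')=\tfrac12\Phi(\rho,\rho)+\tfrac12\Phi(\rho',\rho')-\tfrac14\tr K(\tau\otimes\tau).\]
By Cauchy-Schwarz for the nonnegative form defined by $K$, the traceless part of $K[\tau]$ has squared norm at most $C\tr K(\tau\otimes\tau)$. The state $\psi(\rho)$ is a smooth function of the traceless part of $K[\rho]$. Therefore $\|\psi(\rho)-\psi(\rho')\|_1^2\leq C(\Phi_*-\Phi(\rho,\rho'))$. This gives (a), and shows that $\rho=\rho'$ at every maximizer.

If $\Delta_{xy}=0$, then there is a phase $\sigma$ with $\rho_x=\sigma^x$, $\rho_y=\sigma^y$ and $t_x=t_y=\sigma$. By compactness, $\Delta_{xy}$ is bounded below by a positive function of $\eta$ on the edges that meet $U_\eta$. This proves (b).

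For (c), the phases of $x$ and $y$ differ by at most $2\eta+\|t_x-t_y\|_1$, and $\psi$ is Lipschitz. For (d), draw $x$ from $\pi$ and let $\sigma$ be its phase, or any phase if $x\in U_\eta$. By (c), the inequality holds on average over $x$, and hence for some $x$.\quad$\Box$

\subsection{Changing the law of the bonds}\label{sub:quenched}

We prove Lemma \ref{lem:quenched}. Put $\lambda:=1/(1+\Lambda)$. By (\ref{eq:gibbs}) and (\ref{eq:DV}), we have $\sF_*\leq\lambda^{-1}\log\E Z_J^\lambda$. Changing one bond changes $\log Z_J$ by at most $\|K\|/d_*$. If we reveal the bonds one at a time, the martingale increments of $\log Z_J$ therefore have the form $(pJ_e-p)b_e$, with $b_e$ predictable and $|b_e|\leq\|K\|/d_*$. Their conditional variances add up to at most $Cn/d_*$. Applying (\ref{eq:bennett}) to each increment gives
\[\log\E Z_J^\lambda\leq\lambda\,\E\log Z_J+C\lambda^2n/d_*.\quad\Box\]

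\subsection{Measuring a random sample}\label{sub:sample}

We prove Lemma \ref{lem:sample}. Let $N:=\lceil\kappa^{1/3}n\rceil$, so that $N\leq2\kappa^{1/3}n=o(n)$. Independently of $J$, choose a uniform ordering $x_1,\dots,x_n$ of $V$ and a uniform $j\in\{0,\dots,N-1\}$. Set $T:=\{x_1,\dots,x_j\}$. Measure the sites of $T$ in the state $\varpi^J$, and put $a:=(T,Y_T)$. Let $\nu_a^J$ be the conditional state of the other sites, tensored with $(\Id/q)^{\otimes T}$. Item 1 of Theorem \ref{thm:rigid} is immediate.

We bound the three terms of $\E\sF(\nu_a)$. Replacing the spins of $T$ changes the expected energy by at most $CN$, since $T$ is independent of $J$ and $\E J_e=1$. The replacement does not decrease entropy, by subadditivity, and conditioning on $Y_T$ decreases it by at most $N\log\ell$ on average. Finally, $\E H((\nu_a)_{\rm b}\mid\bP)$ is the mutual information between $J$ and $Y_T$ given $T$, which is at most $N\log\ell$. The lower bound on $\E\sF(\nu_a)$ now follows from (\ref{eq:gibbs}).

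To bound $\Theta$, suppose that all sites are measured. Let $\mathsf h_i$ be the conditional entropy of $Y_{x_{i+1}}$ given the ordering and $Y_{x_1},\dots,Y_{x_i}$. Then $\mathsf h_i-\mathsf h_{i+1}$ is the conditional mutual information of $Y_{x_{i+1}}$ and $Y_{x_{i+2}}$ given the same data. These differences telescope, so their average over $0\leq i<N$ is at most $(\log\ell)/N$.

By Pinsker's inequality and (\ref{eq:factor}), $\|c_{xy}\|_1^2$ is at most $C$ times the mutual information of $Y_x$ and $Y_y$ given $a$, whenever $x,y\notin T$. If $x$ or $y$ is in $T$, then $c_{xy}=0$. Hence $\E\sum_{x\neq y}\|c_{xy}\|_1^2\leq Cn^2/N$, and
\[\E\Theta(\nu_a)\leq C(n^3\kappa/N)^{1/2}\leq Cn\kappa^{1/3}.\quad\Box\]

\subsection{Quadratic forms in bounded vectors}\label{sub:HW}

We prove Lemma \ref{lem:HW}, following \cite{RV}. Let $U$ be a uniformly random subset of $V$, and let $M_U$ be the block of $M$ with rows in $U$ and columns outside $U$. Then $\prodint{\xi}{M\xi}=4\,\E_U\prodint{\xi_U}{M_U\xi_{U^c}}$. By Jensen's inequality, it suffices to treat a fixed $U$.

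Hoeffding's lemma gives $\E e^{\prodint{v}{\xi_x}}\leq e^{2|v|^2}=\E e^{2\prodint{v}{g}}$, where $g$ is a standard Gaussian vector. Apply this first to $\xi_U$ and then to $\xi_{U^c}$. If $s_i$ are the singular values of $M_U$, we get
\[\E e^{4\prodint{\xi_U}{M_U\xi_{U^c}}}\leq\E e^{16\prodint{g}{M_Ug'}}=\prod_i(1-256s_i^2)^{-1/2}\leq e^{256\|M\|_F^2},\]
where the last step uses $256s_i^2\leq1/4$.\quad$\Box$

\appendix

\section{Appendix: the mean-field problems}\label{app}

The interactions in Corollary \ref{cor:quantum} are ferromagnetic. Their phases are therefore the maximizers of $\Phi(\rho,\rho)$, and they satisfy $\sigma=\psi(\sigma)$.

\subsection{Heisenberg ferromagnet}

A phase is proportional to $e^{\beta\mathbf m\cdot\mathbf S}$, where $\mathbf m=\tr\sigma\mathbf S$. Thus $|\mathbf m|$ solves the equation in item 1. Its right side is a rescaled Brillouin function, strictly concave on $[0,\infty)$ and with slope $\beta j(j+1)/3$ at $0$. A positive solution exists exactly when this slope exceeds $1$. It is then unique, and $\mathbf m=0$ is not a local maximum (see also \cite[Section 2.1]{BFU}). So all phases have $|\mathbf m|=m$, and Theorem \ref{thm:main} with $k=2$ gives item 1.

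\subsection{Weighted stirring}

Take $q=\theta$, $K=\beta\Pi$ and $h=0$. The Poisson expansion of $e^{W_J}$ shows that the diagonal of $\omega^J$ is the law of the following colouring: sample the weighted permutation, and give its cycles independent uniform colours in $[\theta]$ \cite{Toth93,Bjornberg}.

Here $\Phi(\rho,\rho)=\frac\beta2\tr\rho^2+S(\rho)$ is the Curie-Weiss-Potts functional of the eigenvalues of $\rho$. By \cite{EW} (see also \cite[Section 2]{BFU}), its only maximizer for $\beta<\beta_c(\theta)$ is $\Id/\theta$. For $\beta>\beta_c(\theta)$ its maximizers are $\frac{1-m}\theta\Id+m\,vv^*$, with $m$ as in item 2 and $v$ a unit vector. Set $m=0$ in the first case. In both cases Theorem \ref{thm:main} applies, with $v$ uniform on the sphere of $\C^\theta$.

If $x$ and $y$ share a cycle with probability $u$, they have the same colour with probability $\frac1\theta+(1-\frac1\theta)u$. By the theorem, the latter tends to
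\[\frac1\theta+m^2\Big(\E\sum_i|v_i|^4-\frac1\theta\Big)=\frac1\theta+\Big(1-\frac1\theta\Big)\frac{m^2}{\theta+1}.\]
So $u\to m^2/(\theta+1)$. When $m=0$, this implies that the longest cycle has length $o(n)$ in probability.

Now let $m>0$, and let $F$ be the fraction of vertices of colour $1$. The theorem gives convergence of all moments of $F$. Hence $F$ converges in law to $\frac{1-m}\theta+m|v_1|^2$, which has no atoms. Given a permutation whose cycles are shorter than $\eps n$, the variable $F$ has mean $1/\theta$ and variance at most $\eps$. By Chebyshev's inequality,
\[(1-\sqrt\eps)\,{\rm Prob}(\text{all cycles are shorter than }\eps n)\leq{\rm Prob}(|F-1/\theta|\leq\eps^{1/4}).\]
Letting $n\to\infty$ and then $\eps\downarrow0$ proves item 2.

\subsection{Hard-core bosons}

Describe $\rho$ by its Bloch vector $v=(v_\perp,v_3)$, so that $|\tr\rho\,\mathsf b|=|v_\perp|/2$ and $\tr\rho\,\mathsf b^*\mathsf b=(1+v_3)/2$. Up to an additive constant,
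\[\Phi(\rho,\rho)=\Big(\frac\beta4|v|^2+S(\rho)\Big)-\frac\beta4(v_3-\mu)^2.\]
The first bracket depends only on $|v|$, and is maximal exactly at $|v|=v_\beta$. If $|\mu|<v_\beta$, the phases therefore have $v_3=\mu$ and $|v_\perp|^2=v_\beta^2-\mu^2$. Conversely, if a phase has $v_\perp\neq0$, the equation $\sigma=\psi(\sigma)$ forces $v_3=\mu$ and $|v|=\tanh(\beta|v|/2)$, so that $|\mu|<v_\beta$. Item 3 now follows from Theorem \ref{thm:main}.

\subsection{Potts antiferromagnet}

We check the hypothesis of Theorem \ref{thm:lattice} for
\[2\Phi(\rho,\rho')=-\beta\sum_i\rho_i\rho_i'+S(\rho)+S(\rho').\]

For every $\beta$ we have $2\Phi_*\geq\log(\lfloor q/2\rfloor\lceil q/2\rceil)$. So any limit of maximizers, as $\beta\to\infty$, is a pair with disjoint supports and at least this much total entropy. Such a pair consists of the uniform laws on complementary sets of sizes $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$. For large $\beta$, all maximizers thus lie in small disjoint closed balls around these finitely many pairs. The balls are convex and contain no symmetric pair. This proves Corollary \ref{cor:potts} with some finite $\beta_0(q)$.

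Now let $q$ be even and $\beta>q$. Choose $t>0$ with $t\coth(t/2)=2\beta/q$, and set
\[u:=\frac t{\beta(1-e^{-t})},\qquad v:=ue^{-t}.\]
Then $u+v=2/q$ and $z:=ue^{\beta v}=ve^{\beta u}$. Up to an additive constant, $2\Phi(\rho,\rho')=\sum_ig(\rho_i,\rho_i')$, where
\[g(x,y):=-\beta xy-x\log x-y\log y+(1+\log z)(x+y)\qquad(x,y\geq0).\]
For fixed $x$, the maximum over $y$ is attained only at $y=ze^{-\beta x}$. The derivative of this maximum is $\chi(x):=\log(z/x)-\beta ze^{-\beta x}$.

The function $\chi$ vanishes at $v$, at $u$, and at the solution of $x=ze^{-\beta x}$, which lies strictly between them. Its derivative vanishes only where $xe^{-\beta x}=1/(\beta^2z)$, hence at most twice. So these three zeros are simple and there are no others. Since $\chi>0$ near $0$ and $g$ is symmetric, the maximizers of $g$ are exactly $(u,v)$ and $(v,u)$.

Assigning each of these to half of the colours produces two probability vectors. Hence the maximizers of $\Phi$ are precisely the $\binom q{q/2}$ pairs obtained in this way. None of them is symmetric, and Corollary \ref{cor:potts} follows with $\beta_0(q)=q$.

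\end{document}
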